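\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\title{Presenting the Torelli group uniformly in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Torelli}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
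\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}
\maketitle

\begin{abstract}
We prove that one finite list of relations presents the Torelli group $\Torelli_g^1$ in every large genus. More precisely, there is a finite set of relations in some fixed genus $D$ whose copies on the $D$-element sets of handles form a complete set of relations among the Church--Putman generators. In particular, $\Torelli_g^1$ has a presentation of size polynomial in $g$. We prove the same for the cells of every dimension in a classifying space. The main new ingredient is the high connectivity of a complex of handles with prescribed homology classes, on which $\Torelli_g^1$ acts with a single simplex as fundamental domain.
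\end{abstract}

\section{Introduction}

Church and Putman \cite{CP} showed that generators for the Torelli group can be found in a bounded genus and then copied along the handles of a larger surface. This paper shows that the same is true of the relations, of the relations among the relations, and so on.

\para{The Torelli group}
Let $\Sigma_g^1$ be a compact oriented surface of genus $g$ with one boundary component, and let $\Mod_g^1$ be its mapping class group. The action on first homology gives a surjection $\Mod_g^1\to\Sp_{2g}(\Z)$, whose kernel is the \emph{Torelli group} $\Torelli_g^1$. We write $\Torelli_g$ for the Torelli group of the closed surface.

\para{Generators}
Johnson \cite{JohnsonI} proved that $\Torelli_g^1$ is finitely generated for $g\geq3$. His generating set has exponential size, and Putman \cite{PutmanSmall} found one of cubic size. Church and Putman put this in the following form. View $\Sigma_g^1$ as a disc with $g$ handles attached in order along its boundary, and set $[g]=\{1,\ldots,g\}$. For $I\subset[g]$, the disc and the handles indexed by $I$ form a subsurface $S_I\cong\Sigma^1_{\abs I}$. This gives an injection
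\[\iota_I\colon\Torelli^1_{\abs I}\longrightarrow\Torelli_g^1.\]
Let $s_1,\ldots,s_{42}$ be Johnson's generators for $\Torelli_3^1$. By \cite[Proposition 4.5]{CP}, for all $g\geq3$ the group $\Torelli_g^1$ is generated by the elements
\[s_{a,I}=\iota_I(s_a)\qquad(1\leq a\leq42,\ \ I\subset[g],\ \ \abs I=3).\]
This was the input for their theorem that each term of the Johnson filtration is generated in bounded genus.

\para{Earlier work on relations}
The question of whether the Torelli group is finitely presented goes back to Birman \cite{Birman}. Putman \cite{PutmanInfinite} found an infinite presentation, and Ershov \cite{Ershov} proved finite presentability for some partial Torelli subgroups of the automorphism group of a free group. There is also a series of results about homology. Kassabov--Putman \cite{KP} and Miller--Patzt--Wilson \cite{MPW} established finite generation and stability for the second homology as a module over the symplectic group, and Minahan--Putman \cite{MP} computed it rationally in large genus. Recently Gaifullin \cite{GaifullinHomology} proved that $\HH_k(\Torelli_g;\Z)$ is finitely generated for $k\leq g-2$.

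\para{A uniform presentation}
Let $r$ be a word in the generators of $\Torelli_D^1$, and let $J\subset[g]$ have $D$ elements. Relabelling the handles by the increasing bijection $[D]\to J$ turns $r$ into a word $r_J$ in the generators of $\Torelli_g^1$. Our main theorem is as follows.

\begin{maintheorem}[Uniform presentation]
\label{main:presentation}
There exist an integer $D\geq3$ and a finite set $\mathcal R$ of words in the generators of $\Torelli_D^1$ such that for every $g\geq D$,
\[\Torelli_g^1=\big\langle\, s_{a,I}\ \big|\ r_J\ \text{ for $r\in\mathcal R$ and $J\subset[g]$ with $\abs J=D$}\,\big\rangle.\]
\end{maintheorem}

This presentation has $42\binom g3$ generators and $\abs{\mathcal R}\binom gD$ relations, whose lengths are bounded independently of $g$. The kernel of the surjection $\Torelli_g^1\to\Torelli_g$ is the fundamental group of the unit tangent bundle of the closed surface, so adding $2g+1$ relations gives a presentation of $\Torelli_g$.

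\begin{remark}
For each fixed $g\geq D$, Theorem~\ref{main:presentation} includes the finite presentability of $\Torelli_g^1$, which we do not assume. Its point, however, is that neither $D$ nor $\mathcal R$ depends on $g$. Finite presentability in each genus would not prevent new relations from appearing for arbitrarily large $g$.
\end{remark}

Along the way we prove the following, with a constant that can be computed.

\begin{maintheorem}[Amalgam decomposition]
\label{main:amalgam}
There is a constant $D_0$ such that for all $g$, the group $\Torelli_g^1$ is the colimit of its subgroups $\iota_I(\Torelli^1_{\abs I})$ with $\abs I\leq D_0$, taken over the inclusions between the sets $I$.
\end{maintheorem}

\para{Higher dimensions}
Theorem~\ref{main:presentation} is the two-dimensional case of a statement about classifying spaces. In every dimension, finitely many cells suffice up to relabelling the handles. Theorem~\ref{theorem:model} below makes this precise, and has the following consequence.

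\begin{maintheorem}[Polynomial classifying spaces]
\label{main:cells}
For every $k\geq1$ there is a polynomial $p_k$ such that for all sufficiently large $g$, the group $\Torelli_g^1$ has a classifying space whose $k$-skeleton has exactly $p_k(g)$ cells.
\end{maintheorem}

The degree of $p_k$ must be at least $3k$; see Proposition~\ref{proposition:lower}.

\para{The complex of standard handles}
The usual complexes of curves or subsurfaces have infinitely many orbits under the Torelli group, since homology classes distinguish their vertices. We work instead with a complex $\cX(g,m)$ of disjoint handles, each of which has the homology classes of one of the first $m$ handles of $\Sigma_g^1$. Its quotient by $\Torelli_g^1$ is one simplex, and the stabilizers are Torelli groups of smaller genus. The definition is in \S\ref{section:handles}. The main technical result of the paper is the following.

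\begin{maintheorem}[Connectivity]
\label{main:connectivity}
For every $k\geq0$ there is a constant $m_k$ such that $\cX(g,m)$ is $k$-connected whenever $g\geq m\geq m_k$.
\end{maintheorem}

For $k=0$, this follows from the generating set of Church and Putman. In general, we first break a sphere into spheres of small support. The homology of such a support may involve all $g$ handles, but it can be moved off any prescribed set of spare handles by a bounded number of Eichler transformations. We then show that each of these transformations can be undone at the cost of a fixed proportion of the spare handles. This uses the connectivity of the complex of homologous curves, proved in homology by Minahan \cite{Minahan} and in homotopy by Gaifullin \cite{GaifullinCurves}.

\para{Finiteness}
Theorem~\ref{main:connectivity} reduces everything to a bounded genus $n$. It remains to show that all relations in genus $n$ follow from finitely many relations in some larger genus. Here we borrow from Gaifullin \cite{GaifullinHomology} the idea of treating one transvection at a time by means of homologous curves, and then invoking the bounded generation of $\Sp_{2n}(\Z)$. For relations there is a difficulty that does not arise for homology: the result of treating a matrix in this way might depend on how it was factored. The ambiguity lies in the symplectic $K_2$ of an infinite product of copies of $\Z$, and we show that it disappears when the genus is doubled.

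\begin{remark}
The finiteness argument is not effective, so we obtain neither a value for $D$ nor the list $\mathcal R$. We also do not treat the deeper terms of the Johnson filtration. They are finitely generated in large genus by Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP}, and we do not know whether they have uniform presentations.
\end{remark}

\para{Outline}
In \S\ref{section:complexes} we define our complexes and prove two preliminary connectivity results. Theorems~\ref{main:connectivity} and~\ref{main:amalgam} are proved in \S\ref{section:connectivity}. The finiteness argument occupies \S\ref{section:finite}, which is independent of \S\ref{section:connectivity}. In \S\ref{section:models} we combine the two to prove Theorems~\ref{main:presentation} and~\ref{main:cells}, and give the lower bound.

\section{Complexes of handles and pants}
\label{section:complexes}

We fix conventions in \S\ref{section:conventions} and define $\cX(g,m)$ in \S\ref{section:handles}. We study the effect of extra boundary components in \S\ref{section:holes}, and an auxiliary complex of pairs of pants in \S\ref{section:pants}. From now on we write $G_g=\Torelli_g^1$.

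\subsection{Conventions and quoted results}
\label{section:conventions}

\para{Gluing}
Every space is $(-2)$-connected, and $(-1)$-connected means nonempty. The join of an $a$-connected and a $b$-connected complex is $(a+b+2)$-connected. The subgroup of $\pi_k(X)$ \emph{generated by} a collection of $k$-spheres is the one generated by all classes freely homotopic to one of them; for $k=1$ it is normal. We will often use the following consequences of the van Kampen, Mayer--Vietoris and Hurewicz theorems.
\begin{enumerate}
\item[(G1)] Attaching contractible complexes to $X$ along $j$-connected subcomplexes induces an isomorphism on $\pi_i$ for $i\leq j$ and a surjection on $\pi_{j+1}$.
\item[(G2)] If $k\geq1$, and $X$ and these subcomplexes are $(k-1)$-connected, then the kernel on $\pi_k$ is generated by the spheres in the subcomplexes.
\end{enumerate}

\para{Surfaces}
Curves, arcs and subsurfaces are taken up to isotopy. We use the change of coordinates principle and the standard facts about minimal position \cite[Chapters 1 and 2]{FM} without comment. In particular, we identify the objects disjoint from a given system with the objects on the cut surface.

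A \emph{block} is a subsurface of positive genus with one boundary component, lying in the interior of $\Sigma_g^1$. Its homology is a \emph{symplectic sublattice} of $\HH_1(\Sigma_g^1)$, that is, one on which the intersection form $\ang{\cdot,\cdot}$ is unimodular. The \emph{genus} of such a lattice is half its rank. We need two elementary facts.
\begin{enumerate}
\item[(S1)] Pairwise orthogonal nonzero symplectic sublattices of the homology of a block $B$ are the homology groups of disjoint blocks inside $B$.
\item[(S2)] Any $r$ vectors in a symplectic lattice of genus greater than $r$ are orthogonal to a symplectic sublattice of genus $1$.
\end{enumerate}
The first holds because the mapping class group surjects onto the symplectic group. For the second, put the first vector in a symplectic sublattice of genus $1$, project the others to its orthogonal complement, and induct.

\para{Two connectivity theorems}
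Let $Y$ be a compact connected oriented surface, and let $\widehat Y$ be obtained by capping all of its boundary components with discs. For a primitive $v\in\HH_1(\widehat Y)$, let $\cC_v(Y)$ be the full subcomplex of the curve complex of $Y$ on the curves whose class in $\widehat Y$ is $\pm v$.

\begin{theorem}[Gaifullin \cite{GaifullinCurves}, strengthening Minahan \cite{Minahan}]
\label{theorem:homologous}
If $Y$ is closed of genus $g$, then $\cC_v(Y)$ is $(g-3)$-connected.
\end{theorem}

Let $\cS_h(Y)$ be the complex whose vertices are isotopy classes of orientation-preserving embeddings $\Sigma_h^1\to Y$, and whose simplices are collections with disjoint images.

\begin{theorem}[{Putman \cite[Theorem D]{PutmanPartial}}]
\label{theorem:subsurfaces}
If $Y$ has genus $g\geq h\geq1$, then $\cS_h(Y)$ is $\frac{g-(2h+1)}{h+1}$-connected.
\end{theorem}

\subsection{Standard handles}
\label{section:handles}

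Build $\Sigma_g^1$ by gluing copies $X_1,\ldots,X_g$ of a fixed one-holed torus to a disc, along disjoint arcs $\alpha_1,\ldots,\alpha_g$ which occur in this order on the boundary of the disc. Let $e_i$ be the remaining arc of $\partial X_i$, so $e_i\subset\partial\Sigma_g^1$. Put $W_i=\HH_1(X_i)$ and $W_I=\bigoplus_{i\in I}W_i$.

Let $S_I$ be the union of the disc and the $X_i$ with $i\in I$. Up to isotopy, these are the subsurfaces used in \cite{CP}. Matching the handles in increasing order identifies $\Sigma^1_{\abs I}$ with $S_I$ and defines the injection $\iota_I$. These injections are compatible with composition of increasing maps. Let $G_I\leq G_g$ be the image of $\iota_I$.

\begin{definition}
A \emph{standard handle of color $j$} is an isotopy class of embeddings $X_j\to\Sigma_g^1$ which fix $e_j$ pointwise, send $X_j\setminus e_j$ into the interior, and induce the same map on $\HH_1$ as the inclusion. For $m\leq g$, let $\cX(g,m)$ be the complex whose simplices are the collections of disjoint standard handles with colors in $[m]$.
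\end{definition}

Two handles of color $j$ both contain $e_j$, so the vertices of a simplex have distinct colors.

\begin{lemma}
\label{lemma:orbits}
For each nonempty $J\subset[m]$, the group $G_g$ acts transitively on the simplices with color set $J$, and the stabilizer of $\{X_j\mid j\in J\}$ is $G_{[g]\setminus J}$.
\end{lemma}
\begin{proof}
The complement of such a simplex has genus $g-\abs J$ and one boundary component. So its embeddings extend to a mapping class $f$, which fixes $W_J$ pointwise. After precomposing with a mapping class supported on $S_{[g]\setminus J}$, it also fixes $W_{[g]\setminus J}$ pointwise and hence lies in $G_g$. A mapping class fixing the isotopy classes of the inclusions of the $X_j$ has a representative that is the identity on each of them. This gives the stabilizer.
\end{proof}

Thus $\cX(g,m)$ is the nerve of the covering of $G_g$ by the left cosets of the subgroups $G_{[g]\setminus\{j\}}$ with $j\in[m]$, and
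\begin{equation}
\label{eq:intersection}
\bigcap_{j\in J}G_{[g]\setminus\{j\}}=G_{[g]\setminus J}.
\end{equation}

\subsection{Filling holes}
\label{section:holes}

Let $Y'$ be obtained from a surface $Y$ by capping one boundary component, which we call the hole, and assume $\chi(Y')<0$. Let $X$ be a complex whose vertices are essential curves, or arcs with fixed endpoints, on $Y'$. The vertices may carry labels, and those of a simplex must be disjoint and pairwise nonisotopic. Let $X^+$ be the complex whose vertices are the lifts to $Y$ of the vertices of $X$, and whose simplices are the collections with disjoint interiors which project to simplices.

\begin{lemma}
\label{lemma:tree}
The projection $X^+\to X$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
It suffices to see that the fiber over an interior point of a simplex $\sigma$ is contractible. For curves this is due to Kent--Leininger--Schleimer \cite[Theorem 7.1]{KLS}, and the same description applies to arcs. By the Birman exact sequence, the lifts of the system $\sigma$ correspond to the positions of the hole among the complementary regions of the preimage of $\sigma$ in the universal cover of $Y'$. In any other simplex over $\sigma$, exactly one element is doubled and the hole lies between its two copies. These simplices correspond to the components of the preimage of $\sigma$. So the fiber is the tree dual to this preimage.
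\end{proof}

In particular, Theorem~\ref{theorem:homologous} also holds for surfaces of genus $g\geq2$ with boundary.

Let $\cX^b(g,m)$ be defined like $\cX(g,m)$, but on the surface obtained by removing $b$ open discs from the interior of $\Sigma_g^1$. The condition on homology is still imposed in $\HH_1(\Sigma_g^1)$. These complexes occur as follows. Let $\tau$ be a set of $b$ disjoint blocks of total genus $a$ whose homology is orthogonal to $W_{[m]}$, and let $\cX(g,m)_\tau$ be the subcomplex of simplices disjoint from $\tau$. Changing coordinates in the complement of $\tau$ gives
\begin{equation}
\label{eq:link}
\cX(g,m)_\tau\cong\cX^b(g-a,m).
\end{equation}

\begin{lemma}
\label{lemma:holes}
Let $k\geq1$, and suppose that $\cX(g,m)$ is $(k-1)$-connected whenever $g\geq m\geq\mu$, where $\mu\geq1$. If $g\geq m\geq\mu+b$, then $\cX^b(g,m)$ is $(k-1)$-connected. If moreover $b\geq1$, then the map $\cX^b(g,m)\to\cX^{b-1}(g,m)$ which fills the last hole is an isomorphism on $\pi_k$.
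\end{lemma}
\begin{proof}
We induct on $b$, the case $b=0$ being the hypothesis. Regard a standard handle as the arc which cuts it off, labelled by the embedding. Apply Lemma~\ref{lemma:tree} to $X=\cX^{b-1}(g,m)$. Call a vertex of $X^+$ \emph{bad} if the last hole is on the same side of the arc as the handle. The other vertices span $\cX^b(g,m)$.

No two bad vertices are adjacent. This is clear for different colors, and of two adjacent vertices of the same color exactly one is bad. The link of a bad vertex is the join of two complexes. One is the nonempty discrete set of adjacent vertices of the same color. The other consists of the handles of other colors in its complement, and is isomorphic to $\cX^{b-1}(g-1,m-1)$. By induction the link is $k$-connected. By (G1), the inclusion $\cX^b(g,m)\to X^+\simeq X$ is an isomorphism on $\pi_i$ for $i\leq k$. Both assertions follow.
\end{proof}

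\subsection{The complex of pants}
\label{section:pants}

Let $Y$ be a surface with $b$ distinguished boundary components, and possibly others. Fix a primitive $v\in\HH_1(\widehat Y)$. Call a pair of pants in $Y$ \emph{distinguished} if it is bounded by one distinguished component and two vertices of $\cC_v(Y)$. Let $\cP_v(Y)$ be the complex whose simplices are the collections of disjoint distinguished pants.

\begin{proposition}
\label{proposition:pants}
Let $k\geq0$. If $Y$ has genus at least $k+3$ and $b\geq2k+4$, then $\cP_v(Y)$ is $k$-connected.
\end{proposition}
\begin{proof}
The complex $\cC_v(Y)$ is $k$-connected. The curves of a simplex $\sigma$ cut $Y$ into cyclically arranged regions. Each region $R$ has two \emph{ends} coming from $\sigma$, and some number $n$ of holes coming from $\partial Y$. Let $\cL(R)$ be the complex of essential curves in $R$ which separate the two ends. The link of $\sigma$ is the join of the $\cL(R)$.

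We first show that $\cL(R)$ is $(n-2)$-connected if $R$ has positive genus, and $(n-3)$-connected if $R$ is planar. The argument follows Looijenga \cite[\S2]{Looijenga}. There is nothing to prove if $n=0$ or if $R$ is a pair of pants. Otherwise, filling one hole gives a surface $R'$ with $\chi(R')<0$. Let $A$ be the nonempty set of vertices of $\cL(R)$ which become parallel to an end in $R'$. No two of these are adjacent. By Lemma~\ref{lemma:tree}, the subcomplex spanned by the other vertices projects to $\cL(R')$ by a homotopy equivalence. The link of each vertex of $A$ projects isomorphically onto $\cL(R')$. Hence $\cL(R)\simeq A*\cL(R')$, and the assertion follows by induction.

Consequently, if $R$ has $n'$ distinguished holes and is not a distinguished pair of pants, then the connectivity of $\cL(R)$ is at least $n'/2-2$. Call $\sigma$ \emph{good} if one of its regions is a distinguished pair of pants. If $\sigma$ is not good, then its link has connectivity at least $b/2-2\geq k$.

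A simplex containing a good simplex is good. So the barycentric subdivision of $\cC_v(Y)$ is built from the poset of good simplices by adding the other simplices in order of decreasing dimension, each being coned over its link. By (G1), the poset of good simplices is $k$-connected.

Finally, send a good simplex to its set of distinguished pants, and send a simplex of $\cP_v(Y)$ to the set of vertices of $\cC_v(Y)$ bounding its pants. Both maps preserve inclusions, one composite is at most the identity, and the other is at least the identity. They are therefore homotopy inverses.
\end{proof}

\section{Connectivity of the complex of standard handles}
\label{section:connectivity}

We prove Theorem~\ref{main:connectivity} by induction on $k$. For $k=0$ we can take $m_0=4$. Indeed, when $m\geq4$ each generator $s_{a,I}$ fixes a vertex of the simplex $\{X_1,\ldots,X_m\}$, and the translates of this simplex cover $\cX(g,m)$.

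For the rest of the section, let $k\geq1$ and assume that $m_{k-1}$ has been found. After two lemmas in \S\ref{section:twolemmas}, we carry out the inductive step in \S\ref{section:step}.

\subsection{Cutting spheres and moving lattices}
\label{section:twolemmas}

Fix $m=m_{k-1}+k+2$ and $g\geq m$. Put $\cX=\cX(g,m)$ and $H=W_{[m]}^\perp$. The complex $\cX$ is $(k-1)$-connected. For a nonzero symplectic sublattice $U\subset H$, let
\[M(U)\leq\pi_k(\cX)\]
be generated by the spheres which lie in $\cX_B$ for some block $B$ with $\HH_1(B)=U$. By (S1), we have $M(U)\subset M(U')$ whenever $U'\subset U$.

We record one consequence of Lemma~\ref{lemma:holes}. Let $B$ be a block with homology in $H$, and let $\eta$ be an arc in its complement from $\partial B$ to a point of $\partial\Sigma_g^1$ outside $e_1,\ldots,e_m$. Filling the hole left by $B$ maps the subcomplex $\cX_{B\cup\eta}$ of simplices disjoint from $B\cup\eta$ isomorphically onto the complex of the filled surface. Therefore
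\begin{equation}
\label{eq:tether}
\pi_k(\cX_{B\cup\eta})\longrightarrow\pi_k(\cX_B)\quad\text{is an isomorphism.}
\end{equation}

\begin{lemma}[Cutting spheres]
\label{lemma:cutting}
Let $\cX'$ be a subcomplex of $\cX$. Let $\cD$ be a complex whose vertices determine subsurfaces of $\Sigma_g^1$, with those of any simplex being disjoint. Assume the following.
\begin{enumerate}
\item For each simplex $\sigma$ of $\cX'$, including the empty one, the subcomplex $\cD_\sigma$ of simplices disjoint from $\sigma$ is $k$-connected.
\item Each vertex $x$ of $\cD$ contains a block $B_x$ with $\HH_1(B_x)\subset H$.
\end{enumerate}
Then every $k$-sphere in $\cX'$ lies in the subgroup generated by the $M(\HH_1(B_x))$.
\end{lemma}
\begin{proof}
Let $\mathcal Y$ be the union of the joins $\sigma*\cD_\sigma$. It is built from $\cD$ by attaching $\sigma*\cD_\sigma$ along $\partial\sigma*\cD_\sigma$ for nonempty $\sigma$, in order of increasing dimension. By (G1), it is $k$-connected.

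Let $\mathcal Z$ be the union of $\cX$ and the joins $\tau*\cX_\tau$, where $\tau$ ranges over the sets of disjoint blocks of the form $B_x$. The rule $x\mapsto B_x$ extends the inclusion $\cX'\to\cX$ to a simplicial map $\mathcal Y\to\mathcal Z$. So every $k$-sphere in $\cX'$ is nullhomotopic in $\mathcal Z$.

The complex $\mathcal Z$ is built from $\cX$ by coning off the $\cX_{B_x}$, and then attaching $\tau*\cX_\tau$ along $\partial\tau*\cX_\tau$ for $\abs\tau\geq2$. If $\abs\tau\leq k+2$, then $\cX_\tau$ is $(k-1)$-connected by \eqref{eq:link} and Lemma~\ref{lemma:holes}. If $\abs\tau\geq k+3$, then $\partial\tau$ is $k$-connected. Thus $\partial\tau*\cX_\tau$ is $k$-connected whenever $\abs\tau\geq2$, and these attachments do not change $\pi_k$. The lemma follows from (G2).
\end{proof}

For $v,x\in H$ with $\ang{v,x}=0$, the \emph{Eichler transformation}
\[\epsilon_{v,x}(y)=y+\ang{y,v}x+\ang{y,x}v\]
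is a symplectic automorphism of $H$ with inverse $\epsilon_{v,-x}$. Given an orthogonal splitting $H=L\oplus W$, a \emph{move} is a transformation $\epsilon_{v,x}$ with $v\in L$ primitive and $x\in W$. What matters in the next lemma is that the number of moves does not depend on $W$.

\begin{lemma}[Moving lattices]
\label{lemma:moves}
Let $V\subset H$ be a symplectic sublattice of genus $d$, and assume that $L$ has genus at least $2d+2$. Then some product of $4d$ moves takes $V$ into $L$.
\end{lemma}
\begin{proof}
Let $y_1,\ldots,y_{2d}$ be a basis of $V$, and suppose that $y_1,\ldots,y_{i-1}\in L$. It suffices to find two moves which fix these vectors and whose product takes $y_i$ into $L$.

Choose $v\in L$ and $x\in W$ with $\ang{y_j,v+x}=\delta_{ij}$ for $j\leq i$. By (S2), there are $f,f'\in L$ with $\ang{f,f'}=1$ which are orthogonal to $v$ and to $y_1,\ldots,y_i$. The move $\epsilon_{f,x}$ fixes $y_j$ for $j<i$ and takes $y_i$ to $y_i'=y_i+\ang{y_i,x}f$. The vector $v'=v+f'\in L$ satisfies $\ang{y_i',v'}=1$ and $\ang{y_j,v'}=0$ for $j<i$. In particular it is primitive. Let $z$ be the $W$-component of $y_i'$. The move $\epsilon_{v',-z}$ fixes $y_j$ for $j<i$ and takes $y_i'$ into $L$.
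\end{proof}

\subsection{Proof of Theorems~\ref{main:connectivity} and~\ref{main:amalgam}}
\label{section:step}

Keep the notation of \S\ref{section:twolemmas}, and set
\[h=2m+1,\qquad d=(h+1)(k+2),\qquad b=2k+4,\qquad m_k=m+b^{4d}+2d+2.\]
Let $g\geq m_k$. Put $F=\{m+1,\ldots,m+b^{4d}\}$, and write $H=L\oplus W_F$ as an orthogonal sum. The genus of $L$ is at least $2d+2$. Moves will refer to this splitting.

\begin{claim}
\label{claim:small}
The group $\pi_k(\cX)$ is generated by the $M(U)$ for which the orthogonal complement of $U$ in $H$ has genus $d$.
\end{claim}
\begin{proof}[Proof of claim]
We use only that $g>m+d$. Apply Lemma~\ref{lemma:cutting} with $\cX'=\cX$ and $\cD=\cS_h(\Sigma_g^1)$. The complement of any simplex of $\cX$ has genus at least $d$, so the first hypothesis holds by Theorem~\ref{theorem:subsurfaces}. For the second we use a device from \cite{PutmanPartial}. Project a basis of $W_{[m]}$ to the homology of a block of genus $h$. Since $h>2m$, facts (S2) and (S1) give a genus $1$ block inside it with homology in $H$.

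Thus $\pi_k(\cX)$ is generated by spheres disjoint from a genus $1$ block $B$ with homology in $H$. By \eqref{eq:tether}, we may take them to be disjoint from an arc joining $B$ to the boundary as well. Such a sphere is supported on a subsurface of genus $g-1$, cut off by a single arc, whose complex of standard handles is a copy of $\cX(g-1,m)$. If $g-1>m+d$, repeat the argument on this subsurface, joining the next block to the cutting arc. We end with spheres supported on subsurfaces of genus $m+d$ that are cut off by single arcs. The other side of such an arc contains a block of genus $g-m-d$ with homology in $H$.
\end{proof}

For $1\leq a\leq\abs F$, let $M_a$ be generated by the $M(W_J)$ with $J\subset F$ and $\abs J=a$. The next claim is the heart of the proof.

\begin{claim}
\label{claim:move}
If $J\subset F$ has $ba$ elements and $\epsilon=\epsilon_{v,x}$ is a move, then $M(\epsilon W_J)\subset M_a$.
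\end{claim}
\begin{proof}[Proof of claim]
Partition $J$ into sets $J_1,\ldots,J_b$ of size $a$. A block $B$ with homology $\epsilon W_J$ contains disjoint blocks $B_1,\ldots,B_b$ with $\HH_1(B_i)=\epsilon W_{J_i}$. Let $Y$ be the complement of their interiors, with the $\partial B_i$ as distinguished boundary components. Since $\epsilon$ fixes $v$, the class $v$ is orthogonal to $\epsilon W_J$. So $v$ is a primitive class in $\HH_1(\widehat Y)$.

Apply Lemma~\ref{lemma:cutting} with $\cX'=\cX_B$ and $\cD=\cP_v(Y)$. To a pair of pants $P$ bounded by $\partial B_i$ we associate the subsurface $P\cup B_i$. Disjoint pants have different indices $i$, so their subsurfaces are disjoint.

Let $\sigma$ be a simplex of $\cX_B$, and let $Y_\sigma$ be the complement of its handles in $Y$. The genus of $Y_\sigma$ is at least that of $L$, which is at least $k+3$. Since $v$ is orthogonal to $W_{[m]}$, it is a primitive class in $\HH_1(\widehat{Y_\sigma})$. Hence $\cD_\sigma=\cP_v(Y_\sigma)$ is $k$-connected by Proposition~\ref{proposition:pants}.

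It remains to find a block with homology $W_{J_i}$ inside $P\cup B_i$. We have $\epsilon(y)=y+\ang{y,x}v$ for $y\in W_F$, so
\[\HH_1(P\cup B_i)=\Z v\oplus\epsilon W_{J_i}=\Z v\oplus W_{J_i}.\]
Each nonseparating curve $c$ in $B_i$ can be banded to a boundary component of $P\cup B_i$ to give a curve $c'$ of class $[c]+v$. The product of Dehn twists $T_{c'}T_c^{-1}$ acts on $\HH_1(P\cup B_i)$ by $y\mapsto y\pm\ang{y,[c]}v$. These maps generate a group which acts transitively on the complements of $\Z v$. So some mapping class of $P\cup B_i$ takes $B_i$ to a block with homology $W_{J_i}$.
\end{proof}

\begin{claim}
\label{claim:all}
We have $\pi_k(\cX)=M_1$.
\end{claim}
\begin{proof}[Proof of claim]
The mapping classes which fix $W_{[m]}$ pointwise act on $\cX$, and they realize every symplectic automorphism of $H$. Such a mapping class $f$ takes $M(U)$ to $M(fU)$. Basepoints play no role here, since these subgroups are closed under free homotopy. By Claim~\ref{claim:move}, if $f$ realizes a move then $f(M_{ba})\subset M_a$.

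Let $U$ be as in Claim~\ref{claim:small}. Applying Lemma~\ref{lemma:moves} to its orthogonal complement, we find a product $f$ of $4d$ mapping classes realizing moves such that $fU\supset W_F$. The inverse of a move is a move, so
\[M(U)=f^{-1}M(fU)\subset f^{-1}M(W_F)=f^{-1}M_{b^{4d}}\subset M_1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:connectivity}]
Let $g\geq m'\geq m_k$. The complex $\cX(g,m')$ is built from $\cX$ by attaching $\tau*\cX_\tau$ along $\partial\tau*\cX_\tau$, where $\tau$ runs over the nonempty simplices with all colors greater than $m$. The subcomplex $\cX_\tau$ of simplices disjoint from $\tau$ is isomorphic to $\cX(g-\abs\tau,m)$, which is $(k-1)$-connected. By (G1), the complex $\cX(g,m')$ is $(k-1)$-connected and $\pi_k(\cX)\to\pi_k(\cX(g,m'))$ is surjective.

By Claim~\ref{claim:all}, it suffices to show that this map kills $M(W_j)$ for each $j\in F$. Let $B$ be a block with homology $W_j$, and join it to $e_j$ by an arc $\eta$. Thickening $B\cup\eta\cup e_j$ gives a one-holed torus, which can be parametrized as a standard handle of color $j$. The subcomplex $\cX_{B\cup\eta}$ lies in the link of this vertex. By \eqref{eq:tether}, every $k$-sphere in $\cX_B$ is therefore nullhomotopic in $\cX(g,m')$.
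\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:amalgam}]
Take $D_0=m_1-1$. There is nothing to prove for $g\leq D_0$. For $g>D_0$, the group $G_g$ acts on the simply connected complex $\cX(g,g)$ with a simplex as strict fundamental domain. So it is the colimit of the stabilizers of the faces of that simplex \cite[Corollary II.12.21]{BH}. By Lemma~\ref{lemma:orbits}, these are the $G_I$ with $I\subsetneq[g]$. The theorem follows by induction on $g$.
\end{proof}

\section{Finiteness after stabilization}
\label{section:finite}

A \emph{finite free $G$-complex} will mean a CW complex on whose cells $G$ acts freely with finitely many orbits. Thus $G$ has type $F_k$ exactly when it has a $(k-1)$-connected finite free complex. We regard $G_n$ as a subgroup of $G_{n'}$ by means of $\iota_{[n]}$. The goal of this section is the following.

\begin{proposition}
\label{proposition:finite}
Let $k\geq1$ and $n\geq k+5$, and assume that $G_g$ has type $F_k$ for all $g\geq n$. Let $Z$ be a $(k-1)$-connected finite free $G_n$-complex of dimension $k$. Then there exist $n'\geq n$, a finite free $G_{n'}$-complex $Z'$, and a $G_n$-equivariant map $Z\to Z'$ which is trivial on $\pi_k$.
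\end{proposition}

We treat unipotent subgroups of the symplectic group in \S\ref{section:unipotent}, pass to the whole group in \S\ref{section:transport}, and prove the proposition in \S\ref{section:kill}.

Write $\Gamma_g=\Mod_g^1$ and $Q_g=\Sp_{2g}(\Z)$. Both groups have type $F_\infty$. Let $E_g$ be the Teichm\"uller space of $\Sigma_g^1$, with geodesic boundary of length $1$ and with markings taken up to isotopies that fix the boundary. This is a contractible manifold on which $\Gamma_g$ acts freely and properly. Fix an invariant triangulation. The letters $K,K',K_1,\ldots$ denote finite subcomplexes. For $B\subset Q_g$, put
\[E_g(B,K)=\bigcup\,\{\gamma K\mid\text{$\gamma\in\Gamma_g$ has image in $B$}\}.\]
This subcomplex is $G_g$-invariant, and $E_g(1,K)$ is a finite free $G_g$-complex. We drop the subscript $g$ when it is clear.

\subsection{Unipotent subgroups}
\label{section:unipotent}

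\begin{definition}
For subgroups $P'\leq P\leq Q$, write $P'\preceq_\ell P$ if for every $K$ there is some $K'\supset K$ with the following property. For $0\leq j\leq\ell$, every map
\[(D^j,\partial D^j)\longrightarrow(E(P,K),E(P',K))\]
is homotopic in $E(P,K')$, relative to the boundary, to a map into $E(P',K')$.
\end{definition}

This relation is transitive. Translating by $\Gamma$, the same $K'$ works for every pair of cosets $qP'\subset qP$.

\begin{lemma}
\label{lemma:transvection}
Let $t_v\in Q$ be the transvection along a primitive class $v$. If $g\geq\ell+2$, then $1\preceq_\ell\ang{t_v}$.
\end{lemma}
\begin{proof}
Put $t=t_v$ and $P=\ang t$. Let $\Gamma_P$ be the preimage of $P$, and let $\chi\colon\Gamma_P\to\Z$ record the power of $t$. We choose signs so that $\chi(T_c)=1$ for every curve $c$ of class $\pm v$. The complex $\cC_v(\Sigma_g^1)$ is $(\ell-1)$-connected and $\Gamma_P$ acts freely on $E$. So there is a $\Gamma_P$-equivariant map $\mu\colon E^{(\ell)}\to\cC_v(\Sigma_g^1)$. Likewise, there is a continuous $h\colon E\to\R$ with $h(\gamma x)=h(x)+\chi(\gamma)$ for $\gamma\in\Gamma_P$.

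For $x\in E^{(\ell)}$, write $\mu(x)=\sum a_ic_i$ in barycentric coordinates. For $s\in\R$, let $\Phi_s(x)$ be obtained from $x$ by a Fenchel--Nielsen twist of $sa_i$ full turns about each $c_i$, where one full turn has the effect of $T_{c_i}$. This is continuous in $(s,x)$ and $\Gamma_P$-equivariant.

Fix $K$. The set $\mu(K^{(\ell)})$ meets finitely many simplices. Hence for $x\in K^{(\ell)}$ we have
\[\Phi_s(x)=\Big(\prod_iT_{c_i}^{\lfloor sa_i\rfloor}\Big)x',\]
where $x'$ lies in a compact set independent of $s$ and $x$. The sum $\sum_i\lfloor sa_i\rfloor$ differs from $s$ by at most $3g$. So there is some $K_1$ such that
\begin{equation}
\label{eq:flow}
\Phi_s(\gamma K^{(\ell)})\subset E\big(t^{\chi(\gamma)+\lfloor s\rfloor},K_1\big)\qquad\text{for all $s\in\R$ and $\gamma\in\Gamma_P$.}
\end{equation}
Choose $r$ with $\abs h\leq r$ on $K$, and a continuous $\theta\colon\R\to\R$ which vanishes on $[-r,r]$ and satisfies $\abs{\theta(s)-s}\leq r$. Consider the homotopy
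\[x\longmapsto\Phi_{-\lambda\theta(h(x))}(x)\qquad(0\leq\lambda\leq1)\]
of the $\ell$-skeleton of $E(P,K)$. It is stationary on $E(1,K)$ and stays in $E(P,K_1)$. For $x\in\gamma K$ we have $\abs{\theta(h(x))-\chi(\gamma)}\leq2r$. So by \eqref{eq:flow} it ends in $E(1,K')$ for a suitable $K'\supset K_1$. The lemma follows by cellular approximation.
\end{proof}

\begin{lemma}
\label{lemma:semidirect}
Let $A,U\leq Q$, where $A$ normalizes $U$ and $A\cap U=1$. If $1\preceq_\ell U$, then $A\preceq_\ell AU$.
\end{lemma}
\begin{proof}
Fix $K$. For each simplex $\sigma$ of $E(AU,K)$ choose $a_\sigma\in A$ with $\sigma\subset E(a_\sigma U,K)$. If $\sigma\subset E(A,K)$, choose it so that $\sigma\subset E(a_\sigma,K)$. By properness of the action, there is a finite set $F\subset A\cong AU/U$ such that $a_\tau\in a_\sigma F$ whenever $\tau$ is a face of $\sigma$. Since $FU=UF$, for each $K_1$ there is some $K_2$ such that, for all such $\tau$ and $\sigma$,
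\[E(a_\tau U,K_1)\subset E(a_\sigma U,K_2)\qquad\text{and}\qquad E(a_\tau,K_1)\subset E(a_\sigma,K_2).\]

We construct a homotopy of the $\ell$-skeleton of $E(AU,K)$, stationary on $E(A,K)$, one dimension at a time. We require that on each simplex $\sigma$ it stay in $E(a_\sigma U,K_1)$ and end in $E(a_\sigma,K_1)$, where $K_1$ depends only on the dimension. Suppose that this has been done on the proper faces of $\sigma$. Then $\sigma$ and the track of its boundary form a disc in $E(a_\sigma U,K_2)$ with boundary in $E(a_\sigma,K_2)$. The hypothesis $1\preceq_\ell U$ extends the homotopy over $\sigma$. The finished homotopy shows that $A\preceq_\ell AU$.
\end{proof}

Fix a symplectic basis for each $W_i$. This determines the root system $\{\pm\varepsilon_i\pm\varepsilon_j,\ \pm2\varepsilon_i\}$ of type $C_g$ and the root subgroups $U_\alpha=\{x_\alpha(r)\mid r\in\Z\}$ of $Q$.

\begin{lemma}
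\label{lemma:unipotent}
Let $g\geq\ell+3$. Then $1\preceq_\ell U$ if $U$ is a root subgroup, or if $U$ is generated by the root subgroups of a positive system of roots.
\end{lemma}
\begin{proof}
For long roots, this is Lemma~\ref{lemma:transvection}. A short root subgroup $U_\alpha$ is generated by $t_{v+w}t_v^{-1}t_w^{-1}$ for two distinct orthogonal basis vectors $v$ and $w$. Put
\[S=\ang{t_v}\times\ang{t_w}\times\ang{t_{v+w}}=\ang{t_v}\times\ang{t_w}\times U_\alpha.\]
The two previous lemmas give $1\preceq_{\ell+1}S$ and $U_\alpha\preceq_{\ell+1}S$. Consider a disc of dimension $j\leq\ell$ in $(E(U_\alpha,K),E(1,K))$. By the first relation, it can be pushed through some $E(S,K_1)$ into $E(1,K_1)$. This homotopy is a $(j+1)$-disc with boundary in $E(U_\alpha,K_1)$, and by the second relation it can be pushed into some $E(U_\alpha,K_2)$. Hence $1\preceq_\ell U_\alpha$.

For a positive system, ordering the roots by height expresses $U$ as an iterated semidirect product, in which each step adjoins a root subgroup normalizing the previous group. Apply Lemma~\ref{lemma:semidirect} and transitivity at each step.
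\end{proof}

\subsection{Transport by the Steinberg group}
\label{section:transport}

Let $\Omega\subset Q_n$ be the finite generating set consisting of the $x_\alpha(\pm1)$. Choose a lift $\tilde s\in\Gamma_n$ of each $s\in\Omega$. For $K\subset E_n$, put $K^+=K\cup\bigcup_s\tilde sK$. Then $E_n(q,K^+)$ contains $E_n(q,K)$ and every $E_n(qs,K)$.

\begin{proposition}
\label{proposition:transport}
Let $n\geq k+5$, and let $K\subset E_n$ have dimension at most $k+1$. There exist $K'\subset E_{2n}$ and $G_n$-equivariant maps
\[\rho_q\colon E_n(q,K^+)\longrightarrow E_{2n}(1,K')\qquad(q\in Q_n)\]
such that, for all $q\in Q_n$ and $s\in\Omega$, the restrictions of $\rho_q$ and $\rho_{qs}$ to $E_n(qs,K)$ are equivariantly homotopic in $E_{2n}(1,K')$.
\end{proposition}

The essential feature is that $K'$ does not depend on $q$. To obtain this we treat all $q$ at once, by working over the ring $R=\Z^\Lambda$ for an index set $\Lambda$. Note that $\Sp_{2g}(R)=Q_g^\Lambda$.

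\para{The Steinberg group}
Let $\St_g(R)$ be the Steinberg group of type $C_g$; see \cite{Stein}. It has generators $x_\alpha(r)$ for $r\in R$. Its relations are additivity in $r$, and Chevalley's commutator formula for each pair of roots that are not opposite. It contains lifts $w$ of the elements of the Weyl group, which satisfy $wx_\alpha(r)w^{-1}=x_{w\alpha}(\pm r)$.

Tavgen$'$ \cite{Tavgen} proved that for $n\geq2$, every element of $Q_n$ is a product of boundedly many elements of root subgroups. Inserting trivial factors, we may use the same sequence of roots for every element. Hence $\St_n(R)\to\Sp_{2n}(R)$ is surjective. The next lemma is the usual argument for the centrality of $K_2$; compare \cite[\S5]{Milnor}.

\begin{lemma}
\label{lemma:central}
Let $\kappa$ lie in the kernel of $\St_n(R)\to\Sp_{2n}(R)$. Its image in $\St_{2n}(R)$ is a product of generators whose roots involve only the indices $n+1,\ldots,2n$.
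\end{lemma}
\begin{proof}
Let $\varepsilon=\pm\varepsilon_j$ with $j>n$. The generators for the roots $2\varepsilon$ and $\varepsilon\pm\varepsilon_i$ with $i\leq n$ generate a subgroup normalized by $\St_n(R)$. By the commutator formula, its elements are products of these generators in a fixed order, so it injects into $\Sp_{4n}(R)$. Hence $\kappa$ centralizes it. Also, $\kappa$ commutes with the generators involving only indices greater than $n$.

The commutator formula expresses all other generators in terms of these. For a short root, use $\pm\varepsilon_i\pm\varepsilon_{i'}=(\pm\varepsilon_i-\varepsilon_j)+(\varepsilon_j\pm\varepsilon_{i'})$. For the long root $\pm2\varepsilon_i$, use the commutator of $x_{\pm\varepsilon_i-\varepsilon_j}(1)$ and $x_{2\varepsilon_j}(r)$. So $\kappa$ is central in $\St_{2n}(R)$. It therefore equals its conjugate by a lift of the Weyl group element exchanging the first $n$ indices with the last $n$.
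\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:transport}]
We proceed in three steps.

\medskip\noindent\emph{Step 1: transport.}
Fix a family $(Z_i)_{i\in\Lambda}$ of free $G_n$-complexes of dimension at most $k+1$. For a family $B=(B_i)$ of subsets of $Q_{2n}$, define
\[\cM(B)=\varinjlim_{K_1}\ \prod_{i\in\Lambda}\big[Z_i,\,E_{2n}(B_i,K_1)\big]^{G_n},\]
where the brackets denote equivariant homotopy classes. Suppose that $1\preceq_{k+2}P$ and $q\in Q_{2n}^\Lambda$. Then $\cM(q)\to\cM(qP)$ is a bijection. For surjectivity, push in the orbits of cells of the $Z_i$ one dimension at a time; the required enlargement of $K_1$ is independent of $i$. For injectivity, do the same for $Z_i\times[0,1]$ relative to its ends.

For $p\in P^\Lambda$, we thus have a bijection
\[\cM(q)\xrightarrow{\ \cong\ }\cM(qP)=\cM(qpP)\xleftarrow{\ \cong\ }\cM(qp).\]
These define a right action of $P^\Lambda$ on $\bigsqcup_q\cM(q)$. If $P'\leq P$ also satisfies $1\preceq_{k+2}P'$, then the two actions agree on $(P')^\Lambda$. By Lemma~\ref{lemma:unipotent}, this applies to the root subgroups and to the groups $U$ given by positive systems. Each Steinberg relation holds in one of the groups $U^\Lambda$. We conclude that $\St_{2n}(R)$ acts on $\bigsqcup_q\cM(q)$, covering right multiplication on $Q_{2n}^\Lambda$.

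This action commutes with precomposition by equivariant maps between families $(Z_i)$, and with reindexing of $\Lambda$. Moreover, let $s\in\Omega$, regarded as a constant family. A family of maps representing an element of $\cM(q)$ also represents an element of $\cM(qs)$, after enlarging $K_1$. By construction, $s$ takes the first element to the second.

\medskip\noindent\emph{Step 2: independence of the factorization.}
The first $n$ and last $n$ handles of $\Sigma_{2n}^1$ lie on disjoint copies of $\Sigma_n^1$. This gives a homomorphism $\Gamma_n\times\Gamma_n\to\Gamma_{2n}$. Choose an equivariant map $\nu\colon E_n\times E_n\to E_{2n}$ and a point $o\in E_n$.

Let $q\in Q_n^\Lambda$, and let $f=(f_i\colon Z_i\to E_n(q_i,K_1))$ be a family of equivariant maps. Given $c\in Q_n^\Lambda$, choose lifts $\tilde c_i\in\Gamma_n$ and put
\[f^c=\big(z\mapsto\nu(f_i(z),\tilde c_io)\big)_{i\in\Lambda}\in\cM((q,c)).\]
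As $G_n$ is finitely generated, $E_n(1,K_2)$ is connected for some $K_2$ containing $o$. So any two choices of $\tilde c_io$ are joined by a path in $E_n(c_i,K_2)$, and $f^c$ is independent of the lifts. The preimage in $\Gamma_n$ of a root subgroup $U_\alpha\leq Q_n$ is also finitely generated. The same argument shows that for $p\in U_\alpha^\Lambda$, the elements $f^c$ and $f^{cp}$ agree in $\cM((q,cU_\alpha))$. In other words, $p$ takes $f^c$ to $f^{cp}$ when it acts through the last $n$ indices.

By Lemma~\ref{lemma:central}, the kernel of $\St_n(R)\to\Sp_{2n}(R)$ therefore fixes $f^1$. So if $\tilde q\in\St_n(R)$ is a lift of $q$, the element
\[\rho(f)=f^1\cdot\tilde q^{\,-1}\in\cM(1)\]
does not depend on the lift. By the last paragraph of Step 1, it commutes with precomposition and reindexing, and it does not change if we regard $f$ as lying over $qs$ rather than $q$.

\medskip\noindent\emph{Step 3: conclusion.}
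Take $\Lambda=Q_n$, and let $f$ be the family of identity maps of the $E_n(q,K^+)$, where the member indexed by $q$ lies over $q$. Let $(\rho_q)$ represent $\rho(f)$. For $s\in\Omega$, consider the family of identity maps of the $E_n(qs,K)$. If its member indexed by $q$ is regarded as lying over $q$, then its image under $\rho$ is represented by the restrictions of the $\rho_q$. If that member is regarded as lying over $qs$, then the image is represented by the restrictions of the $\rho_{qs}$. These two families are thus equal in $\cM(1)$. Since $\Omega$ is finite, one $K'$ accommodates all of the resulting homotopies.
\end{proof}

\subsection{Proof of Proposition~\ref{proposition:finite}}
\label{section:kill}

We first deal with homology, using products of free modules as in the finiteness criterion of Bieri--Eckmann \cite{BE}.

\begin{lemma}
\label{lemma:homology}
Under the hypotheses of Proposition~\ref{proposition:finite}, there is a $G_n$-equivariant map from $Z$ to some $E_{2n}(1,K')$ which is zero on $\HH_k$.
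\end{lemma}
\begin{proof}
Choose an equivariant cellular map $Z\to E_n$. Let $\Theta=\HH_k(Z)$, and let $A$ be the right module $\prod_\Theta\Z\Gamma_n$. The chain groups of $E_n(1,K)$ are finitely generated and free over $\Z G_n$, so tensoring with them commutes with products. Hence
\begin{equation}
\label{eq:product}
\HH_k(G_n;A)=\varinjlim_K\ \prod_\Theta\ \bigoplus_{q\in Q_n}\HH_k(E_n(q,K)),
\end{equation}
where we may restrict to $\dim K\leq k+1$. An element $s\in Q_n$ acts by sending a cycle in the summand $q$ to the same cycle in the summand $qs$.

Since $G_n$ has type $F_k$, its homology commutes with products in degrees less than $k$. Thus $\HH_j(G_n;A)=0$ for $0<j<k$, and $\HH_0(G_n;A)=\prod_\Theta\Z Q_n$. Since $Q_n$ and $\Gamma_n$ have type $F_\infty$, the groups $\HH_j(Q_n;\prod_\Theta\Z Q_n)$ and $\HH_j(\Gamma_n;A)$ vanish for $j>0$. The Hochschild--Serre spectral sequence now gives
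\[\HH_0(Q_n;\HH_k(G_n;A))=0.\]

Consider the element of \eqref{eq:product} whose coordinate at $z\in\Theta$ is the image of $z$ in the summand $q=1$. It can be written as $\sum_{s\in\Omega}(y_s\cdot s-y_s)$. So there is a single $K$, with $E_n(1,K)$ containing the image of $Z$, for which the following holds. In $\bigoplus_q\HH_k(E_n(q,K))$, the image of each $z$ in the summand $1$ is a finite sum of differences
\[(\text{$y$ in the summand $qs$})-(\text{$y$ in the summand $q$}),\]
where $y$ is a cycle in $E_n(q,K)\cap E_n(qs,K)$. Apply Proposition~\ref{proposition:transport} to this $K$. The homomorphism $\sum_q(\rho_q)_*$ kills all such differences. Hence $(\rho_1)_*$ kills the image of every $z$.
\end{proof}

For $k=1$ we need one more lemma. It describes relations by means of endomorphisms of a free group, as in the work of Day--Putman \cite{DP}.

\begin{lemma}
\label{lemma:abelian}
Let $n\geq6$, and let $\Delta$ be the Cayley graph of $G_n$ for a finite generating set. There is an equivariant map from $\Delta$ to some $E_{2n}(1,K')$ under which $\pi_1(\Delta)$ has abelian image.
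\end{lemma}
\begin{proof}
Let $F=\pi_1(\Delta/G_n)$ be the free group on the generators, so that $N=\pi_1(\Delta)$ is the kernel of $F\to G_n$. The generators $x$, their inverses, and the $\tilde s$ generate $\Gamma_n$ as a monoid, subject to finitely many relations of the form $w=1$. To each of these letters we assign an endomorphism of $F$. To $x^{\pm1}$ we assign conjugation by $x^{\pm1}$, and to $\tilde s$ we assign some $\psi_s$ lifting conjugation by $\tilde s$ on $G_n$. Composing, we get an endomorphism $\psi_w$ for each word $w$. Let $N_0\subset N$ be the finite set of elements $\psi_w(x)x^{-1}$, where $w$ is a defining relator and $x$ is a generator.

The space $E_n/G_n$ is a $K(G_n,1)$ with an action of $Q_n$. Choose a cellular map $a\colon\Delta/G_n\to E_n/G_n$ inducing $F\to G_n$, and realize each $\psi_s$ by a self-map of $\Delta/G_n$. Then $a\circ\psi_s$ is freely homotopic to $s\circ a$. Choose $K$ of dimension at most $2$ so that $E_n(1,K)/G_n$ contains the image of $a$, these homotopies, and nullhomotopies of the elements of $N_0$. Apply Proposition~\ref{proposition:transport} with $k=1$, and enlarge $K'$ so that $E_{2n}(1,K')$ is connected.

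Let $\bar\rho_q$ be the map on quotients induced by $\rho_q$. The map $\bar\rho_q\circ q\circ a$ induces a homomorphism
\[\Psi_q\colon F\longrightarrow\pi_1\big(E_{2n}(1,K')/G_{2n}\big),\]
well defined up to conjugacy, which kills $N_0$. We have free homotopies
\[\bar\rho_q\circ q\circ a\circ\psi_s\ \simeq\ \bar\rho_q\circ qs\circ a\ \simeq\ \bar\rho_{qs}\circ qs\circ a,\]
so $\Psi_q\circ\psi_s$ is conjugate to $\Psi_{qs}$. It follows that $N_1=\bigcap_q\ker\Psi_q$ is a normal subgroup which contains $N_0$ and is mapped into itself by every $\psi_w$. Our endomorphisms therefore define an action of $\Gamma_n$ on $F/N_1$. An element of $N$ acts by conjugation, and it also acts trivially because it is trivial in $\Gamma_n$. Hence $[F,N]\subset N_1\subset\ker\Psi_1$. The composite of a lift of $a$ with $\rho_1$ is the required map.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:finite}]
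Start with the map $Z\to E_{2n}(1,K')$ from Lemma~\ref{lemma:homology}. Let $\Delta$ be a $(k-1)$-connected finite free $G_{2n}$-complex of dimension $k$, taken to be a Cayley graph if $k=1$. Map the $k$-skeleton of $E_{2n}(1,K')$ to $\Delta$ equivariantly and cellularly, and attach the remaining cells to $\Delta$ by this map. The result is a $(k-1)$-connected finite free $G_{2n}$-complex $Z_1$, and the map $Z\to Z_1$ is zero on $\HH_k$. If $k\geq2$, we are done by the Hurewicz theorem.

If $k=1$, apply Lemma~\ref{lemma:abelian} in genus $2n$ to $\Delta=Z_1^{(1)}$. After attaching finitely many free $G_{4n}$-orbits of cells to the target, we can extend the resulting map to $Z_1\to Z'$. The image of $\pi_1(Z_1)$ is abelian, and $\pi_1(Z)$ maps into the commutator subgroup of $\pi_1(Z_1)$. So $Z\to Z'$ is trivial on $\pi_1$.
\end{proof}

\section{Uniform classifying spaces}
\label{section:models}

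We construct the classifying spaces in \S\ref{section:construction} and bound their size from below in \S\ref{section:lower}.

\subsection{Proof of Theorems~\ref{main:presentation} and~\ref{main:cells}}
\label{section:construction}

\begin{definition}
A \emph{uniform complex} $Z$ consists of a free $G_g$-complex $Z_g$ for each $g\geq0$, together with cellular maps $Z_{\abs I}\to Z_g$ for $I\subset[g]$ that are $\iota_I$-equivariant and compatible with composition.

Given a cellular map $\varphi\colon S^{j-1}\to Z_w$, we \emph{attach a $j$-cell of width $w$} as follows. For each $g$ and each $I\subset[g]$ with $\abs I=w$, attach a free orbit $G_g\times D^j$ to $Z_g$ along the image of $\varphi$ under the map for $I$. The cells of this orbit have \emph{support} $I$. A uniform complex is \emph{finite} if it is obtained from the empty one by finitely many such attachments.
\end{definition}

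Let $Z$ be finite and $I\subset[g]$. The map $Z_{\abs I}\to Z_g$ is then an embedding, and we call its image $Z_I$. The cells of $Z_g$ with support contained in $I$ form a subcomplex isomorphic to $G_g\times_{G_I}Z_I$.

\begin{theorem}
\label{theorem:model}
For every $k\geq0$ there is a finite uniform complex $Z$ of dimension at most $k+1$ such that $Z_g$ is $k$-connected for all sufficiently large $g$.
\end{theorem}
\begin{proof}
For $k=0$, take one $0$-cell of width $0$ and $42$ edges of width $3$, one for each $s_a$. Then $Z_g$ is the Cayley graph on the $s_{a,I}$, which is connected for $g\geq3$.

Now let $k\geq1$. Suppose that $Z$ is finite of dimension at most $k$, and that $Z_g$ is $(k-1)$-connected for $g\geq g_0$. In particular, $G_g$ has type $F_k$ for these $g$. Choose $m\geq m_k$ greater than the width of every cell, and let $n=\max(g_0+m,k+5)$.

\setcounter{claim}{0}
\begin{claim}
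\label{claim:local}
For $g\geq n$, the group $\pi_k(Z_g)$ is generated by the $G_g$-translates of spheres in the subcomplexes $Z_I$ with $\abs I=n$.
\end{claim}
\begin{proof}[Proof of claim]
This is trivial for $g=n$, so let $g>n$. The support of each cell omits some $j\in[m]$. So $Z_g$ is covered by the translates of the $Z_{[g]\setminus\{j\}}$ with $j\in[m]$. By \eqref{eq:intersection}, each nonempty intersection of members of this cover is a single translate of some $Z_{[g]\setminus J}$ with $J\subset[m]$, and hence is $(k-1)$-connected. By Lemma~\ref{lemma:orbits} the nerve is $\cX(g,m)$, which is $k$-connected by Theorem~\ref{main:connectivity}.

Cone off each member of the cover. The cones cover the resulting space with the same nerve. They are contractible, and nonempty intersections of two or more of them are $(k-1)$-connected. The nerve theorem \cite[Theorem 6]{Bjorner} says that if every nonempty $t$-fold intersection is $(k-t+1)$-connected, then the union and the nerve have the same homotopy groups through degree $k$. So the coned-off space is $k$-connected. By (G2), the group $\pi_k(Z_g)$ is generated by spheres in members of the cover. These are copies of $Z_{g-1}$, and the claim follows by induction on $g$.
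\end{proof}

Apply Proposition~\ref{proposition:finite} to $Z_n$, and let $n'$ be the genus it provides.

\begin{claim}
\label{claim:kill}
Let $I\subset[n']$ have $n$ elements. After attaching finitely many $(k+1)$-cells of width $n'$, every $k$-sphere in $Z_I$ becomes nullhomotopic in $Z_{n'}$.
\end{claim}
\begin{proof}[Proof of claim]
The injections $\iota_I$ and $\iota_{[n]}$ are conjugate in $\Gamma_{n'}$ by change of coordinates, so they differ by an automorphism of $G_{n'}$. Hence there is a $G_I$-equivariant cellular map $Z_I\to Z'$ which is trivial on $\pi_k$, with $Z'$ a finite free $G_{n'}$-complex. Let $C$ be the mapping cylinder of $G_{n'}\times_{G_I}Z_I\to Z'$. It is again a finite free complex. As $Z_{n'}$ is $(k-1)$-connected, the inclusion $G_{n'}\times_{G_I}Z_I\to Z_{n'}$ extends equivariantly over $C^{(k)}$. Attach one cell of width $n'$ for each orbit of $(k+1)$-cells of $C$, so that the map extends over $C^{(k+1)}$. Every $k$-sphere in $Z_I$ is nullhomotopic in $C^{(k+1)}$, which proves the claim.
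\end{proof}

Make these attachments for every $n$-element subset of $[n']$. When $g\geq n'$, each $n$-element subset of $[g]$ lies in an $n'$-element subset. So the new cells kill all of the generators in Claim~\ref{claim:local}, and the new $Z_g$ is $k$-connected for every $g\geq n'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:presentation}]
For $k=1$, the construction attaches finitely many $2$-cells of a single width $D=n'$ to the Cayley graphs. Their attaching maps may be taken to be edge loops, which spell a finite set $\mathcal R$ of words. For $g\geq D$, the complex $Z_g$ is simply connected, and $Z_g/G_g$ is the presentation complex of the stated presentation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:cells}]
Take a finite uniform complex $Z$ of dimension at most $k$ with $Z_g$ being $(k-1)$-connected for large $g$. Let $w_1,\ldots,w_r$ be the widths of its cells. Then $Z_g/G_g$ has $p_k(g)=\sum_i\binom g{w_i}$ cells. Attaching free orbits of cells of dimension greater than $k$ makes $Z_g$ contractible, and the quotient is the required classifying space.
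\end{proof}

\subsection{A lower bound}
\label{section:lower}

The standard method of abelian cycles (see for instance Sakasai \cite{Sakasai}) shows that the widths must grow with the dimension.

\begin{proposition}
\label{proposition:lower}
For $g\geq3k$, every classifying space for $G_g$ has at least $\frac{g!}{(g-3k)!\,6^k\,k!}$ cells of dimension $k$. Consequently $\deg p_k\geq3k$ in Theorem~\ref{main:cells}, and $D\geq6$ in Theorem~\ref{main:presentation}.
\end{proposition}
\begin{proof}
The Johnson homomorphism $\tau\colon G_g\to\bigwedge^3\HH_1(\Sigma_g^1)$ maps the Torelli group of a genus $3$ block $B$ onto $\bigwedge^3\HH_1(B)$ \cite{JohnsonAbelian}. Let $a_i$ be a basis vector of $W_i$, and for a triple $I$ put $a_I=\bigwedge_{i\in I}a_i$. Given disjoint triples $I_1,\ldots,I_k$, choose disjoint blocks with homology $W_{I_j}$, and elements $f_j$ supported on them with $\tau(f_j)=a_{I_j}$. These elements commute, so they define a class in $\HH_k(G_g)$. Its image under $\tau_*$ is $a_{I_1}\wedge\cdots\wedge a_{I_k}\in\bigwedge^k(\bigwedge^3\HH_1(\Sigma_g^1))$. These images are linearly independent as $\{I_1,\ldots,I_k\}$ varies, and counting them gives the bound.
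\end{proof}

\end{document}
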